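\documentclass[12pt,a4paper]{amsart}
\usepackage{amsopn,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\trinorm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\setcomp}[2]{\left\{#1\;:\;#2\right\}}
\newcommand{\wone}{\omega_1}
\newcommand{\real}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\DD}{\mathscr{D}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Spaces of density $\wone$ and LUR renormings]{Banach spaces of density $\wone$ and locally uniformly rotund renormings}
\author{Claude}
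\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B03; 46B26; 03E57; 54D30}
\keywords{Strictly convex, locally uniformly rotund, norm, Proper Forcing Axiom}

\begin{abstract}
We prove that, under the Proper Forcing Axiom, every Banach space of
density $\wone$ admits an equivalent locally uniformly rotund norm and
a bounded linear injection into $c_0(\wone)$. This settles a question
of Avil\'es.
\end{abstract}

\maketitle

\section{Introduction}

A norm on a real Banach space is {\em locally uniformly rotund}, or
{\em LUR}, if $\norm{x-y_n}\to0$ for all unit vectors $x$ and $y_n$
with $\norm{x+y_n}\to2$. Such a norm is {\em strictly convex}, meaning
that there are no proper segments in its unit sphere. It is also {\em
sequentially Kadec}, meaning that weak and norm convergence of
sequences agree on that sphere. By a classical theorem of Kadec, every
separable space can be given an equivalent LUR norm (cf
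\cite[Section II.2]{dgz}). In this paper we ask what remains of this
theorem at the first uncountable density.

The known renorming theorems for non-separable spaces all assume some
structure. For instance, an unconditional basis provides an injection
into $c_0(\Gamma)$, from which Troyanski built an LUR norm. Smith and
Troyanski recall this construction in \cite{st}, where they go on to
decide, by topological means, which spaces with unconditional bases
have strictly convex dual renormings. Similar injections lie behind
the results on weakly compactly generated spaces \cite{troy} and on
projectional resolutions of the identity \cite{ziz}. In the other
direction, $\ell_\infty$ has no equivalent sequentially Kadec norm (cf
\cite[Section II.7]{dgz}), $\ell_\infty/c_0$ has no equivalent strictly
convex norm \cite{bou}, and certain spaces of functions on trees have
neither \cite{hay90,hay99}. All of these counterexamples have density
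at least $\mathfrak{c}$.

Avil\'es asked whether there is a Banach space of density $\wone$ that
admits neither an equivalent strictly convex norm nor an equivalent
sequentially Kadec norm; see \cite{msz}. Under the Continuum
Hypothesis, $\ell_\infty/c_0$ is such a space. A Suslin line yields a
space of density $\wone$ with no strictly convex renorming
\cite{hjnr}, and $\mathfrak{b}=\wone$ yields one with no LUR renorming
(\cite[Chapter 2]{tod89}, cf \cite{msz}). Recently, Manev, Sobota and
Zdomskyy found a Grothendieck space that answers the question
positively in a model of $\wone<\mathfrak{c}$ \cite{msz}. We show that
the answer is negative under the Proper Forcing Axiom (PFA), in a
strong sense. The topology of pointwise convergence is denoted by
$\tau_p$.

\begin{thm}\label{main}
Assume PFA, and let $K$ be a compact Hausdorff space of weight at most
$\wone$. Then
\begin{enumerate}
\item there is a bounded, linear, $\tau_p$-$\tau_p$ continuous
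injection of $C(K)$ into $c_0(\wone)$;
\item $C(K)$ admits an equivalent $\tau_p$-lower semicontinuous LUR
norm.
\end{enumerate}
Consequently, every Banach space of density at most $\wone$ admits an
equivalent LUR norm and a bounded linear injection into $c_0(\wone)$.
\end{thm}

Since PFA is consistent relative to a supercompact cardinal, the
question of Avil\'es is independent of ZFC, relative to the same
assumption. Moreover, PFA implies $\mathfrak{c}=\omega_2$ (see
\cite[Chapter 31]{jech} for both facts). So under this axiom Kadec's
theorem holds in every density below $\mathfrak{c}$, and $\ell_\infty$
shows that it goes no further.

The closest earlier result is due to Todorcevic \cite{tod06}. Under
forcing axioms that follow from PFA, he showed that every Banach space
of density $\wone$ admits an operator into $c_0(\wone)$ with
non-separable range, and has a quotient with a Schauder basis of length
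$\wone$. There one may pass to an uncountable subfamily of functionals
and ignore a large kernel. For renorming purposes no vector may be
ignored, and this is the difficulty we have to overcome.

We attach to each countable elementary submodel a compact semigroup of
self-maps of $K$, and select a minimal idempotent in it. Our functionals
have the form $x\mapsto x(s)-x(t)$, where the idempotent identifies $s$
with $t$. Functionals of this kind can be forced to fall into countably
many $w^*$-null families. Idempotence and minimality guarantee that
there are enough of them. The forcing uses Todorcevic's method of
models as side conditions \cite{tod84}, and our use of countable
closures is suggested by Balogh's work on countable tightness
\cite{bal}. The semigroup is a relative of the semigroups of finitely
satisfiable types studied in model theory \cite{new}.

The semigroup, the forcing and the proof of Theorem \ref{main} occupy
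Section \ref{lur}, where the key step is Lemma \ref{master}. In Section
\ref{examples}, we obtain $C^\infty$ norms for scattered compacta of
weight $\wone$, and show that Martin's Axiom cannot replace PFA.

\section{Locally uniformly rotund norms}\label{lur}

Throughout this section, $K$ is a non-empty compact Hausdorff space of
weight at most $\wone$, and $(x_\alpha)_{\alpha<\wone}$ is a norm dense
family in $C(K)$. For $\alpha<\wone$ and $x\in C(K)$, put
\begin{align*}
R_\alpha&=\setcomp{(s,t)\in K^2}{x_\beta(s)=x_\beta(t)\text{ for all }\beta<\alpha},\\
\osc_\alpha(x)&=\max\setcomp{x(s)-x(t)}{(s,t)\in R_\alpha},\\
X_\alpha&=\setcomp{x\in C(K)}{\osc_\alpha(x)=0}.
\end{align*}
The $R_\alpha$ form a decreasing family of closed equivalence
relations. By the Stone--Weierstrass theorem, $X_\alpha$ is the closed
unital algebra generated by the $x_\beta$, $\beta<\alpha$. Thus each
$X_\alpha$ is separable and $C(K)=\bigcup_{\alpha<\wone}X_\alpha$. If
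$\lambda$ is a limit ordinal then
\begin{equation}\label{cont}
X_\lambda=\overline{\bigcup_{\alpha<\lambda}X_\alpha}
\qquad\text{and}\qquad
\osc_\lambda(x)=\inf_{\alpha<\lambda}\osc_\alpha(x),
\end{equation}
the second equality being a consequence of compactness.

We need a little set theory, for which we refer to \cite{dow,jech}. Fix
a regular cardinal $\kappa$, large enough that $H(\kappa)$ contains the
power sets of $K^K$, $C(K)$, $\wone$ and all the $K^n$. By a {\em
model} we mean a countable elementary submodel $N$ of $H(\kappa)$ that
contains $K$, its topology and $(x_\alpha)_{\alpha<\wone}$ as elements.
Then $\delta_N=N\cap\wone$ is a countable limit ordinal. Every element
of $H(\kappa)$ belongs to some model. A model contains everything that
is definable in $H(\kappa)$ from its elements, and its countable
elements are subsets of it. In particular, if $N\in N'$ are models then
$N\subseteq N'$ and $\delta_N<\delta_{N'}$.

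The {\em countable closure} of $H\subseteq K^n$ is the set
$$
[H]=\bigcup\setcomp{\overline{A}}{A\subseteq H\text{ is countable}}.
$$
Let $N$ be a model and $H\in N$. Then $[H]\in N$. By elementarity, each
point of $[H]\cap N$ lies in the closure of a countable set
$A\subseteq H$ with $A\in N$, and then $A\subseteq H\cap N$. Therefore
\begin{equation}\label{closure}
\overline{[H]\cap N}=\overline{H\cap N}\subseteq[H].
\end{equation}
We give $K^K$ the product topology, and let its elements act on tuples
coordinatewise.

\begin{defn}
Let $N$ be a model. A {\em requirement} is a pair $(\mathbf{t},H)$,
where $\mathbf{t}\in H\subseteq K^n$ for some $n\geq1$, and $H\in N$.
The tuple $\mathbf{t}$ need not belong to $N$. We set
\begin{align*}
E_N&=\setcomp{e\in K^K}{e(\mathbf{t})\in\overline{H\cap N}\text{ for every requirement }(\mathbf{t},H)},\\
F_N&=\setcomp{u\in K^K}{u(\mathbf{t})\in[H]\text{ for every requirement }(\mathbf{t},H)}.
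\end{align*}
\end{defn}

\begin{lem}\label{basic}
Let $N$ be a model.
\begin{enumerate}
\item $E_N$ is non-empty and compact.
\item If $e\in E_N$ and $u\in F_N$ then $e\circ u\in E_N$. Moreover,
$E_{N'}\subseteq F_N$ for every model $N'\supseteq N$. In particular,
$E_N$ is closed under composition.
\item If $e\in E_N$ then $(t,e(t))\in R_{\delta_N}$ for all $t\in K$,
and $e(t)=t$ for all $t\in K\cap N$.
\item For each $\beta<\wone$, there is $u\in F_N$ such that
$(u(s),u(t))\in R_\beta$ whenever $(s,t)\in R_{\delta_N}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). Each requirement determines a closed subset of $K^K$, so it is
enough to satisfy finitely many of them. Given finitely many
requirements, let $t_1,\ldots,t_m$ be distinct points that include all
the entries of their tuples. Let $H^*$ be the set of
$(t_1',\ldots,t_m')\in K^m$ for which the substitution
$t_i\mapsto t_i'$ carries $\mathbf{t}$ into $H$, for each of the given
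requirements $(\mathbf{t},H)$. The definition of $H^*$ involves only
the sets $H$ and some finite lists of indices, so $H^*\in N$. As $H^*$
contains $(t_1,\ldots,t_m)$, it is non-empty, and hence has an element
$(t_1',\ldots,t_m')$ in $N$. Any map sending each $t_i$ to $t_i'$
satisfies the given requirements.

(2). If $(\mathbf{t},H)$ is a requirement then so is
$(u(\mathbf{t}),[H])$. Thus
$e(u(\mathbf{t}))\in\overline{[H]\cap N}=\overline{H\cap N}$, by
(\ref{closure}). The second assertion holds because $H\in N'$ and
$H\cap N'$ is countable.

(3). If $\beta<\delta_N$ and $a\leq x_\beta(t)\leq b$, with $a,b$
rational, then the closed set $x_\beta^{-1}[a,b]$ belongs to $N$ and
contains $t$, so it contains $e(t)$. Hence $x_\beta(e(t))=x_\beta(t)$.
If $t\in N$, use the requirement $(t,\{t\})$.

(4). Take a model $N'$ with $N,\beta\in N'$. We look for $u$ such that
$u(\mathbf{t})\in\overline{H\cap N'}$ for all requirements
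$(\mathbf{t},H)$ of $N$, and $(u(s),u(t))\in R_\beta$ for all
$(s,t)\in R_{\delta_N}$. Such a map lies in $F_N$. These are closed
conditions, so again we need only consider finitely many. List the
distinct points involved as $t_1,\ldots,t_m$, define $H^*\in N$ as in
(1), and let $J=\setcomp{(i,j)}{(t_i,t_j)\in R_{\delta_N}}$. Consider
the following statement about $\alpha<\wone$:
$$
\text{some }(t_1',\ldots,t_m')\in H^*\text{ satisfies }
(t_i',t_j')\in R_\alpha\text{ for all }(i,j)\in J.
$$
It holds for all $\alpha<\delta_N$, as $(t_1,\ldots,t_m)$ shows. If it
failed for some $\alpha<\wone$, the least such $\alpha$ would belong to
$N$. So it holds for $\alpha=\beta$, and by elementarity there is a
witness in $N'$. Any map sending each $t_i$ to $t_i'$ is as required.
\end{proof}

We quote the basic structure theorem for compact semigroups, which goes
back to Ellis and Numakura.

\begin{thm}[{cf \cite[Section 2.2]{hs}}]\label{ellis}
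Let $E$ be a non-empty semigroup with a compact Hausdorff topology,
such that $w\mapsto wv$ is continuous for each $v\in E$. Then there is
an idempotent $e\in E$ for which $eEe$ is a group with identity $e$.
\end{thm}

\begin{lem}\label{master}
For every model $N$, there is $e\in E_N$ such that $e\circ e=e$ and
\begin{enumerate}
\item[($*$)] if $(s,t)\in R_{\delta_N}$ and $\beta<\wone$, then there
exists $(s',t')\in R_\beta$ with $e(s')=e(s)$ and $e(t')=e(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $w\mapsto w\circ v$ is continuous on $K^K$ for each $v$. So by
Lemma \ref{basic}, parts (1) and (2), Theorem \ref{ellis} applies to
$E_N$. Let $e$ be the idempotent that it provides. Given $\beta$, take
$u$ from Lemma \ref{basic} (4). Since $e\circ u\in E_N$, the map
$$
w=e\circ u\circ e=e\circ(e\circ u)\circ e
$$
belongs to the group $eE_Ne$. Let $v$ be its inverse there. Then
$v=e\circ v$, and so
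$$
e\circ u\circ v=w\circ v=e.
$$
If $(s,t)\in R_{\delta_N}$ then $(v(s),v(t))\in R_{\delta_N}$, by Lemma
\ref{basic} (3). Hence $s'=u(v(s))$ and $t'=u(v(t))$ fulfil ($*$).
\end{proof}

For each model $N$, we fix one such idempotent and call it $e_N$. A
{\em link on} $N$ is a triple $\gamma=(N,s,t)$, where $s,t\in K$ and
$e_N(s)=e_N(t)$. We write $\gamma(x)=x(s)-x(t)$ for $x\in C(K)$. By
Lemma \ref{basic} (3),
\begin{equation}\label{vanish}
\gamma(x_\alpha)=0\quad\text{whenever $\gamma$ is a link on $N$ and }
\alpha<\delta_N.
\end{equation}
The next partial order is designed to produce a continuous chain of
models, together with a colouring of links in which each colour class
is $w^*$-null. Fix a model $N_0$.

\begin{defn}\label{poset}
Let $\PP$ be the set of all $p=(\NN_p,A_p,c_p,B_p)$ such that
\begin{enumerate}
\item $\NN_p$ is a finite set of models, totally ordered by $\in$, with
least element $N_0$;
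\item $A_p$ assigns a finite subset $A_p(N)$ of $H(\kappa)$ to each
$N\in\NN_p$;
\item $c_p$ is a function into $\omega$, whose domain is a finite set
of links on members of $\NN_p$;
\item if $N,N'\in\NN_p$ and $N\in N'$, then $e_N$, the elements of
$A_p(N)$, and the links on $N$ in $\dom c_p$ all belong to $N'$;
\item $B_p$ is a finite subset of $\wone$.
\end{enumerate}
We put $q\leq p$ if $\NN_p\subseteq\NN_q$, $A_p(N)\subseteq A_q(N)$ for
all $N\in\NN_p$, $c_p\subseteq c_q$, $B_p\subseteq B_q$, and
\begin{equation}\label{promise}
|\gamma(x_\alpha)|<1\quad\text{whenever }\alpha\in B_p,\
\gamma\in\dom c_q\setminus\dom c_p\text{ and }c_q(\gamma)\in\ran c_p.
\end{equation}
\end{defn}

This relation is clearly transitive. Recall that $\PP$ is {\em proper}
if the following holds for all large regular $\theta$ and all countable
$M\prec H(\theta)$ containing the parameters that define $\PP$. Every
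$p\in\PP\cap M$ has an extension $p'$ such that, for each dense open
$\DD\subseteq\PP$ in $M$, every $q\leq p'$ is compatible with a member
of $\DD\cap M$. PFA asserts that any $\wone$ dense subsets of a proper
partial order are all met by a single filter.

\begin{lem}\label{proper}
The partial order $\PP$ is proper.
\end{lem}

\begin{proof}
Take $M$ as above, so that $M$ contains $H(\kappa)$, $N_0$ and the
function $N\mapsto e_N$. Then $M_1=M\cap H(\kappa)$ is a model. Given
$p\in\PP\cap M$, form $p'$ by adding $M_1$ to $\NN_p$, with
$A_{p'}(M_1)=\varnothing$. Let $\DD\in M$ be dense and open, and let
$q\leq p'$. By extending $q$, we can assume that $q\in\DD$.

Let $M_1\in M_2\in\cdots\in M_m$ be the members of $\NN_q$ from $M_1$
upwards. The {\em lower part} of $q$ consists of the set
$\NN_q\cap M_1$, the restriction of $A_q$ to this set, and the
restriction of $c_q$ to links on its members. By Definition \ref{poset}
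(4), the lower part is an element of $M$. Let $(s_j,t_j)$,
$1\leq j\leq n$, list the pairs of points that occur in the remaining
links of $\dom c_q$.

Call $r\in\DD$ a {\em copy} of $q$ if $\NN_q\cap M_1$ is an initial
segment of $\NN_r$, and the restrictions of $A_r$ and $c_r$ to this
segment are those in the lower part of $q$. The other links in
$\dom c_r$ will be called its {\em upper links}. The set of copies
belongs to $M$ and contains $q$. We claim that there is a copy $r\in M$
such that
\begin{equation}\label{small}
|\gamma(x_\alpha)|<1\quad\text{for every upper link $\gamma$ of $r$ and
every }\alpha\in B_q.
\end{equation}

If $n=0$ then, by elementarity, $M$ contains a copy with no upper
links. Suppose that $n\geq1$. Let $H$ be the set of all
$(s_1',t_1',\ldots,s_n',t_n')\in K^{2n}$ which list the pairs occurring
in the upper links of some copy. Then $H\in M\cap H(\kappa)=M_1$, and
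$H$ contains $\mathbf{t}=(s_1,t_1,\ldots,s_n,t_n)$. By Lemma
\ref{basic} (2),
$$
e=e_{M_1}\circ e_{M_2}\circ\cdots\circ e_{M_m}\in E_{M_1},
$$
so $e(\mathbf{t})\in\overline{H\cap M_1}$. Now $e(s_j)=e(t_j)$ for every
$j$. Indeed, suppose that $(M_i,s_j,t_j)\in\dom c_q$. For $l>i$, the
points $s_j$ and $t_j$ belong to $M_l$, so $e_{M_l}$ fixes them. They
are then sent to the same point by $e_{M_i}$. Thus $e(\mathbf{t})$ lies
in the open set
$$
\setcomp{(s_1',t_1',\ldots,s_n',t_n')}{|x_\alpha(s_j')-x_\alpha(t_j')|<1
\text{ for all }\alpha\in B_q,\ j\leq n},
$$
and this set must meet $H\cap M_1$. By elementarity, a point of the
intersection comes from a copy $r\in M$. This proves the claim.

Since $r\in M_1$, all the models of $r$, and all the data attached to
them, belong to $M_1$. Since $r$ and $q$ agree on the lower part of
$q$, it follows that
$$
w=(\NN_r\cup\NN_q,\;A_r\cup A_q,\;c_r\cup c_q,\;B_r\cup B_q)
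$$
is an element of $\PP$. We have $w\leq q$ by (\ref{small}). The links
in $\dom c_w\setminus\dom c_r$ are links on the models $M_i$, and
$B_r\subseteq\delta_{M_1}$. So $w\leq r$ by (\ref{vanish}).
\end{proof}

The next result is the only place where PFA is used.

\begin{prop}\label{chain}
Assume PFA. There are models $N_\xi$, $\xi<\wone$, with the following
properties.
\begin{enumerate}
\item $N_\xi,e_{N_\xi}\in N_{\xi+1}$ for all $\xi$, and
$N_\lambda=\bigcup_{\xi<\lambda}N_\xi$ for limit $\lambda$.
\item Let $\Gamma_\xi$ be the set of links on $N_\xi$ that belong to
$N_{\xi+1}$, and let $\Gamma=\bigcup_{\xi<\wone}\Gamma_\xi$. There is a
function $c:\Gamma\longrightarrow\omega$ such that
$$
\setcomp{\gamma\in\Gamma}{c(\gamma)=k\text{ and }|\gamma(x)|\geq\varepsilon}
$$
is finite for all $x\in C(K)$, $k<\omega$ and $\varepsilon>0$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\alpha<\wone$, let $\DD_\alpha$ be the set of $p\in\PP$ such that
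$\alpha\in B_p$ and $\alpha<\delta_N$ for some $N\in\NN_p$. This set is
dense, because any condition can be extended by placing a suitable
model on top.

Fix an enumeration $(z^N_n)_{n<\omega}$ of each model $N$. Given
$\delta_{N_0}<\delta<\wone$ and $p\in\PP$, write $N(p,\delta)$ for the
last $N\in\NN_p$ with $\delta_N<\delta$. For $n<\omega$, let
$\DD_{\delta,n}$ be the set of $p$ for which, with $N=N(p,\delta)$, one
of the following holds:
\begin{enumerate}
\item[(a)] $\delta\in A_p(N)$;
\item[(b)] there is $N'\in\NN_p$ such that $\delta_{N'}=\delta$ and
$z=z^{N'}_n\in A_p(N)$, and moreover $z\in\dom c_p$ if $z$ is a link on
$N$.
\end{enumerate}
This set is dense too. If no $N'\in\NN_p$ has $\delta_{N'}=\delta$, then
all models of $p$ above $N$ contain $\delta$, so we can add $\delta$ to
$A_p(N)$. Otherwise they all contain $z$, so we can add $z$ to
$A_p(N)$. If $z$ is a link on $N$ that is not yet in $\dom c_p$, we
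give it a colour outside $\ran c_p$, and (\ref{promise}) is then
vacuous.

By PFA and Lemma \ref{proper}, some filter $G$ meets all the sets
$\DD_\alpha$ and $\DD_{\delta,n}$. The models that occur in members of
$G$ are totally ordered by $\in$. The map $N\mapsto\delta_N$ is strictly
increasing and unbounded on them, so we can list them in increasing
order as $(N_\xi)_{\xi<\wone}$. Put $\delta_\xi=\delta_{N_\xi}$. By
passing to common extensions in $G$, we see that $e_{N_\xi}\in
N_{\xi+1}$, and that
\begin{equation}\label{later}
A_p(N_\xi)\subseteq N_\eta\quad\text{whenever }p\in G,\ N_\xi\in\NN_p
\text{ and }\eta>\xi.
\end{equation}

Let $\lambda$ be a limit ordinal, $\delta=\sup_{\xi<\lambda}\delta_\xi$
and $p\in G\cap\DD_{\delta,n}$. Then $N(p,\delta)=N_\xi$ for some
$\xi<\lambda$. As $\delta\notin N_{\xi+1}$, (\ref{later}) rules out
(a). So (b) holds, necessarily with $N'=N_\lambda$, and
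$z^{N_\lambda}_n\in N_{\xi+1}$ by (\ref{later}). Since $n$ was
arbitrary, we have proved (1).

Let $c=\bigcup_{p\in G}c_p$. We check that $\Gamma\subseteq\dom c$. If
$\gamma\in\Gamma_\xi$ then $\gamma=z^{N_{\xi+1}}_n$ for some $n$. Take
$\delta=\delta_{\xi+1}$ and $p\in G\cap\DD_{\delta,n}$. Then
$N(p,\delta)=N_\eta$ for some $\eta\leq\xi$. Again (\ref{later}) rules
out (a), so $\gamma\in A_p(N_\eta)$. If $\eta<\xi$ then
$\gamma\in N_\xi$, which is impossible because $N_\xi$ is the first
entry of $\gamma$. Therefore $\eta=\xi$, and (b) gives
$\gamma\in\dom c_p$.

Finally, let $x\in C(K)$, $\varepsilon>0$ and $k\in\ran c$. Choose
$\alpha$ with $\norm{x_\alpha-3x/\varepsilon}_\infty<1$, and $p\in G$
with $\alpha\in B_p$ and $k\in\ran c_p$. If $c(\gamma)=k$ and
$|\gamma(x)|\geq\varepsilon$, then $|\gamma(x_\alpha)|>1$. By
(\ref{promise}), $\gamma$ belongs to the finite set $\dom c_p$.
\end{proof}

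We keep the notation of Proposition \ref{chain}, and write
$\delta_\xi=\delta_{N_\xi}$ and $e_\xi=e_{N_\xi}$. The sequence
$(\delta_\xi)$ is strictly increasing and continuous. Both conclusions
of Lemma \ref{master} are needed to show that $\Gamma$ contains enough
links.

\begin{prop}\label{total}
Let $x\in C(K)$ and $\sigma<\wone$. If $\gamma(x)=0$ for all
$\gamma\in\bigcup_{\eta\geq\sigma}\Gamma_\eta$, then
$x\in X_{\delta_\sigma}$.
\end{prop}

\begin{proof}
The hypothesis says that
\begin{equation}\label{hyp}
x(s)=x(t)\quad\text{whenever }\eta\geq\sigma,\ s,t\in K\cap N_{\eta+1}
\text{ and }e_\eta(s)=e_\eta(t).
\end{equation}
Fix $\xi\geq\sigma$ and put $R=R_{\delta_\xi}$. For $\eta>\xi$ we have
$R\in N_\eta$, and we define
$$
a_\eta=\sup\setcomp{x(s)-x(t)}{(s,t)\in R\cap N_\eta}.
$$
Let $\eta>\xi$ and $(s,t)\in R\cap N_{\eta+1}$. The points $e_\eta(s)$
and $e_\eta(t)$ belong to $N_{\eta+1}$. Since $e_\eta$ is idempotent,
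(\ref{hyp}) gives $x(s)=x(e_\eta(s))$ and $x(t)=x(e_\eta(t))$. Since
$e_\eta\in E_{N_\eta}$, the pair $(e_\eta(s),e_\eta(t))$ lies in
$\overline{R\cap N_\eta}$. Hence $x(s)-x(t)\leq a_\eta$, and so
$a_{\eta+1}=a_\eta$. As the chain of models is continuous, it follows
by induction that $a_\eta=a_{\xi+1}$ for all $\eta>\xi$.

Each $\alpha<\wone$ belongs to some $N_\eta$ with $\eta>\xi$. By
elementarity, that model contains a pair in $R$ at which
$\osc_{\delta_\xi}(x_\alpha)$ is attained. Thus
$\osc_{\delta_\xi}(x)\leq a_{\xi+1}+4\norm{x-x_\alpha}_\infty$ for all
$\alpha$, whence
\begin{equation}\label{attain}
\osc_{\delta_\xi}(x)=a_{\xi+1}.
\end{equation}

Now let $(s,t)\in R\cap N_{\xi+1}$ and $\beta<\delta_{\xi+1}$. By ($*$)
and the elementarity of $N_{\xi+1}$, there is
$(s',t')\in R_\beta\cap N_{\xi+1}$ with $e_\xi(s')=e_\xi(s)$ and
$e_\xi(t')=e_\xi(t)$. By (\ref{hyp}),
$$
x(s)-x(t)=x(s')-x(t')\leq\osc_\beta(x).
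$$
Taking the supremum over $(s,t)$ and the infimum over $\beta$, and
using (\ref{attain}) and (\ref{cont}), we obtain
$\osc_{\delta_\xi}(x)\leq\osc_{\delta_{\xi+1}}(x)$. The reverse
inequality is trivial.

This holds for all $\xi\geq\sigma$. With (\ref{cont}) at limit stages,
it shows that $\osc_{\delta_\xi}(x)$ is constant for $\xi\geq\sigma$.
Since it vanishes for large $\xi$, we have
$\osc_{\delta_\sigma}(x)=0$.
\end{proof}

Our last tool is a version of the renorming method of Troyanski
\cite{troy} and Zizler \cite{ziz}; see also \cite{motv}. We include the
proof in order to keep track of lower semicontinuity. It uses Day's
norm $\norm{\cdot}_{\mathrm{Day}}$, which is an equivalent, strictly
convex and $\tau_p$-lower semicontinuous norm on $c_0(\Delta)$ (cf
\cite[Section II.7]{dgz}).

\begin{lem}\label{renorm}
Let $T:C(K)\longrightarrow c_0(\Delta)$ be a bounded, linear,
$\tau_p$-$\tau_p$ continuous injection. Suppose that there are
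separable subspaces $Z_\gamma\subseteq C(K)$, $\gamma\in\Delta$, such
that every non-zero $x$ lies in the norm closure of
$\bigcup\setcomp{Z_\gamma}{(Tx)(\gamma)\neq0}$. Then $C(K)$ admits an
equivalent $\tau_p$-lower semicontinuous LUR norm.
\end{lem}

\begin{proof}
Let $(z_{\gamma,j})_{j\geq1}$ be dense in $Z_\gamma$. For finite
$A\subseteq\Delta$ and $j,l,m\geq1$, define seminorms by
$$
\norm{x}_{A,j,l}^2=\sum_{\gamma\in A}
\left((Tx)(\gamma)^2+2^{-l}\dist(x,\real z_{\gamma,j})^2\right)
$$
and $\norm{x}_{m,j,l}=\sup\setcomp{\norm{x}_{A,j,l}}{\card A\leq m}$,
where distances are taken in the supremum norm. Set
$$
\trinorm{x}^2=\norm{x}_\infty^2+\norm{Tx}_{\mathrm{Day}}^2
+\sum_{m,j,l\geq1}2^{-m-j-l}\norm{x}_{m,j,l}^2.
$$
This is an equivalent norm, and it is strictly convex because $T$ is
injective. The distance to a line $\real z$ is $\tau_p$-lower
semicontinuous. Indeed, if $z\neq0$, $y_i\to y$ pointwise and
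$\norm{y_i-\lambda_iz}_\infty\leq a$, then the $\lambda_i$ are
eventually bounded, and any cluster point $\lambda$ satisfies
$\norm{y-\lambda z}_\infty\leq a$. So $\trinorm{\cdot}$ is
$\tau_p$-lower semicontinuous.

For a seminorm $\rho$, write
$$
Q_\rho(x,y)=2\rho(x)^2+2\rho(y)^2-\rho(x+y)^2\geq(\rho(x)-\rho(y))^2.
$$
Let $\trinorm{x}=\trinorm{y_n}=1$ and $\trinorm{x+y_n}\to2$. Then
$Q_\rho(x,y_n)\to0$ for each of the seminorms
$\rho=\norm{\cdot}_{m,j,l}$. Given $\varepsilon>0$, choose $\gamma_0$
and $j$ such that $(Tx)(\gamma_0)\neq0$ and $z=z_{\gamma_0,j}$
satisfies $\norm{x-z}_\infty<\varepsilon$. The set
$$
A_0=\setcomp{\gamma\in\Delta}{|(Tx)(\gamma)|\geq|(Tx)(\gamma_0)|}
$$
has finite cardinality $m$. As $Tx\in c_0(\Delta)$, there is $b>0$ such
that
$$
\sum_{\gamma\in A}(Tx)(\gamma)^2\leq
\sum_{\gamma\in A_0}(Tx)(\gamma)^2-2b
$$
whenever $\card A\leq m$ and $A\neq A_0$. Fix $l$ with
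$2^{-l}m\norm{x}_\infty^2<b$, and write $\rho=\norm{\cdot}_{m,j,l}$ and
$\rho_A=\norm{\cdot}_{A,j,l}$. Then $\rho_A(x)^2\leq\rho(x)^2-b$ for all
such $A$.

For $n\geq1$, choose $A_n$ with $\card A_n\leq m$ and
$\rho_{A_n}(x+y_n)^2>\rho(x+y_n)^2-1/n$. Then
$$
Q_\rho(x,y_n)+1/n\geq
Q_{\rho_{A_n}}(x,y_n)+2\left(\rho(x)^2-\rho_{A_n}(x)^2\right).
$$
Both terms on the right are non-negative, so both tend to $0$. Hence
$A_n=A_0$ for large $n$, and $Q_{\rho_{A_0}}(x,y_n)\to0$. In particular,
$$
\dist(y_n,\real z)\to\dist(x,\real z)<\varepsilon.
$$
So all but finitely many $y_n$ lie within $\varepsilon$ of a bounded
subset of a line. Since $\varepsilon$ was arbitrary, $(y_n)$ is
relatively norm compact. By strict convexity, $x$ is its only cluster
point. Therefore $y_n\to x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $(N_\xi)$, $\Gamma$ and $c$ from Proposition \ref{chain}. Since
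$X_{\delta_0}$ is separable, there are points $t_j\in K$, $j<\omega$,
such that no non-zero element of $X_{\delta_0}$ vanishes at all of
them. Let $\Delta$ be the disjoint union of $\Gamma$ and $\omega$. It
has cardinality at most $\wone$. Define
$$
(Tx)(\gamma)=2^{-c(\gamma)}\gamma(x)\quad(\gamma\in\Gamma),
\qquad
(Tx)(j)=2^{-j}x(t_j)\quad(j<\omega).
$$
By Proposition \ref{chain} (2), $T$ maps $C(K)$ into $c_0(\Delta)$. It
is evidently bounded, linear and $\tau_p$-$\tau_p$ continuous. If
$Tx=0$ then $x\in X_{\delta_0}$ by Proposition \ref{total}, and so
$x=0$. This proves (1).

Define the {\em level} of an index by $\ell(\gamma)=\xi+1$ for
$\gamma\in\Gamma_\xi$, and $\ell(j)=0$ for $j<\omega$. Given $x\neq0$,
let $\sigma=\sup\setcomp{\ell(\gamma)}{(Tx)(\gamma)\neq0}$. This is a
countable ordinal, and every link in
$\bigcup_{\eta\geq\sigma}\Gamma_\eta$ vanishes on $x$. By Propositions
\ref{total} and \ref{chain} (1),
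\begin{equation}\label{support}
x\in X_{\delta_\sigma}\qquad\text{and}\qquad
N_\sigma=\bigcup\setcomp{N_{\ell(\gamma)}}{(Tx)(\gamma)\neq0}.
\end{equation}
In view of (\ref{cont}), the spaces
$Z_\gamma=X_{\delta_{\ell(\gamma)}}$ satisfy the hypothesis of Lemma
\ref{renorm}. This proves (2).

Finally, if $X$ has density at most $\wone$ then $(B_{X^*},w^*)$ has
weight at most $\wone$, and $X$ embeds isometrically in $C(B_{X^*})$.
We restrict the operator and the norm to $X$.
\end{proof}

\begin{rem}
If $C(K)$ has an equivalent $\tau_p$-lower semicontinuous LUR norm,
then $K$ has the {\em Namioka property}: every $\tau_p$-continuous map
from a Baire space into $C(K)$ is norm continuous at a dense set of
points (cf \cite[Section VII.7]{dgz}). So under PFA, all compact spaces
of weight $\wone$ have this property.
\end{rem}

\section{Examples}\label{examples}

We first apply the operator $T$ to smooth renormings. A {\em Talagrand
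operator} for $K$ is a bounded linear map
$S:C(K)\longrightarrow c_0(K\times\Delta)$, for some set $\Delta$, with
the following property: each non-zero $x$ satisfies
$|x(t)|=\norm{x}_\infty$ and $(Sx)(t,\gamma)\neq0$ for some
$(t,\gamma)\in K\times\Delta$.

\begin{prop}[{\cite[Corollary 1.5]{hay99}}]\label{talagrand}
If $K$ has a Talagrand operator, then $C(K)$ admits an equivalent norm
that is infinitely Fr\'echet differentiable away from the origin.
\end{prop}

\begin{prop}
Assume PFA. If $K$ is a scattered compact space of weight at most
$\wone$, then $C(K)$ admits an equivalent $C^\infty$-smooth norm.
\end{prop}

\begin{proof}
We begin with a standard observation: if $N$ is a model and $t\in K$,
then $(t,t')\in R_{\delta_N}$ for some $t'\in K\cap N$. The last
non-empty Cantor--Bendixson derivative of a non-empty clopen set is
finite. Compare clopen sets first by the index of this derivative, and
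then by its cardinality. Let $U$ be minimal among the clopen sets in
$N$ that contain $t$, and take $t'$ in its last non-empty derivative.
Then $t'\in N$. If some clopen $V\in N$ contained $t$ but not $t'$,
then $U\cap V$ would contradict the minimality of $U$. So $t$ and $t'$
lie in the same clopen sets from $N$. Since $K$ is zero-dimensional,
elementarity shows that each $x_\beta$, $\beta<\delta_N$, is a uniform
limit of linear combinations of the indicator functions of such sets.
Thus $(t,t')\in R_{\delta_N}$.

Take $T$, $\Delta$ and $\ell$ from the proof of Theorem \ref{main}. For
each $\gamma\in\Delta$, choose an injection
$n_\gamma:K\cap N_{\ell(\gamma)}\longrightarrow\omega$, and set
$$
(Sx)(t,\gamma)=
\begin{cases}
2^{-n_\gamma(t)}(Tx)(\gamma)&\text{if }t\in K\cap N_{\ell(\gamma)},\\
0&\text{otherwise.}
\end{cases}
$$
Then $S$ is a bounded linear map into $c_0(K\times\Delta)$. Let
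$x\neq0$, and let $\sigma$ be as in (\ref{support}). As
$x\in X_{\delta_\sigma}$, our observation yields $t\in K\cap N_\sigma$
with $|x(t)|=\norm{x}_\infty$. By (\ref{support}), we have
$t\in N_{\ell(\gamma)}$ for some $\gamma$ with $(Tx)(\gamma)\neq0$.
Hence $S$ is a Talagrand operator, and Proposition \ref{talagrand}
applies.
\end{proof}

Next, we show that Martin's Axiom is not enough for Theorem \ref{main}.
The example combines Easton's lemma with Haydon's argument for Baire
trees \cite{hay90,hay99}.

\begin{example}
It is consistent with Martin's Axiom and $\mathfrak{c}=\omega_2$ that,
for some scattered compact space $K$ of weight $\wone$, no equivalent
norm on $C(K)$ is strictly convex or sequentially Kadec.
\end{example}

\begin{proof}
Start from the Continuum Hypothesis. Let $\Upsilon$ be the tree of all
functions from countable ordinals into $\omega$, ordered by extension.
It has cardinality $\wone$, and every increasing sequence in it has an
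upper bound. Pass to a ccc extension in which Martin's Axiom and
$\mathfrak{c}=\omega_2$ hold, and keep the old tree. By Easton's lemma
\cite[Lemma 15.19]{jech}, it is still true that countably many cofinal,
upward closed subsets of $\Upsilon$ always have a common point. Let $K$
be the one-point compactification of $\Upsilon$ in its interval
topology.

Let $\norm{\cdot}$ be an equivalent norm on $C(K)$. Write $h_t$ for the
indicator function of $\setcomp{s}{s\preceq t}$, and $C_t$ for the
closed convex hull of $\setcomp{h_u}{u\succeq t}$. The function
$\mu(t)=\inf_{x\in C_t}\norm{x}$ is bounded and increasing. So the sets
$$
\setcomp{t\in\Upsilon}{\mu(u)<\mu(t)+1/n\text{ for all }u\succeq t},
\qquad n\geq1,
$$
are cofinal and upward closed. If $t_0$ lies in all of them, then $\mu$
takes a constant value $m>0$ at all $t\succeq t_0$.

For $t\succeq t_0$, define
$$
g_t=h_t+\sum_{n\geq1}\sum_{\tau\in\{0,1\}^n}2^{-n}\chi_{\{t^\frown\tau\}}.
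$$
Choose a point of $C_{t^\frown\tau}$ for each $\tau\in\{0,1\}^n$. The
average of these $2^n$ points is uniformly within $2^{-n}$ of $g_t$.
Since their norms can be taken arbitrarily close to $m$, we have
$g_t\in C_t$ and $\norm{g_t}=m$.

Thus the distinct functions $g_{t_0^\frown k}$, $k<\omega$, all
minimise the norm on the convex set $C_{t_0}$, so the norm is not
strictly convex. The differences $g_{t_0^\frown k}-h_{t_0}$ are
disjointly supported and have supremum norm $1$. Hence
$g_{t_0^\frown k}\to h_{t_0}$ weakly but not in norm. As
$h_{t_0}\in C_{t_0}$, weak lower semicontinuity gives
$\norm{h_{t_0}}=m$. So the norm is not sequentially Kadec either.
\end{proof}

Lastly, Theorem \ref{main} has no counterpart for dual norms. In ZFC,
the dual of $C[0,\wone]$ has density $\wone$ but no equivalent strictly
convex dual norm \cite{tal}. The same is true of the dual of
$\ell_1(\wone)$ as regards strictly convex dual norms (cf \cite{st}),
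although $\ell_1(\wone)$ has an unconditional basis. So topological
conditions of the kind found in \cite{st} remain necessary for the dual
problem, even under PFA. We do not know whether large cardinals are
needed for the consistency of the conclusion of Theorem \ref{main}, nor
whether PFA implies that every Banach space of density $\wone$ has a
Markushevich basis.

\end{document}
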